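\documentclass[11pt,leqno]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\CSP}[1]{\operatorname{CSP}(#1)}
\newcommand{\SD}{\mathrm{SD}(\vee)}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\sol}{\mathsf{sol}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}

\title{Robust algorithms with polynomial loss\\ for all join-semidistributive CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An algorithm for a constraint satisfaction problem (CSP) is robust with polynomial loss if, for some constant $k$, it violates only an $O(\eps^{1/k})$-fraction of the constraints of any $(1-\eps)$-satisfiable instance. Dalmau, Kozik, Krokhin, Makarychev, Makarychev and Opr\v{s}al gave such an algorithm for every constraint language with a near-unanimity polymorphism. Under the Unique Games Conjecture (UGC), a weaker algebraic condition, called $\SD$, is known to be necessary.

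We prove that $\SD$ is sufficient, which completes the classification of CSPs with polynomial loss. We also show that, under the UGC, $k$ must grow at least linearly with the size of the domain, even for languages with a majority polymorphism. The algebraic part of our proof has a second consequence: $\SD$ implies bounded pathwidth duality, as conjectured by Larose and Tesson.
\end{abstract}

\section{Introduction}

In the problem $\CSP\Gamma$ one assigns values from a finite domain $D$ to variables, subject to constraints whose relations come from a fixed finite set $\Gamma$, the \emph{constraint language}. An algorithm that solves satisfiable instances may be useless when a few constraints are corrupted. Following Zwick~\cite{Zwi98}, a polynomial-time algorithm is called \emph{robust with loss $g$} if, whenever some assignment violates at most an $\eps$-fraction of the constraints, it finds one that violates at most a $g(\eps)$-fraction, where $g(\eps)\to0$ as $\eps\to0$. The algorithm is not given $\eps$, and for a randomized algorithm the bound is on the expectation. This paper determines the languages for which $g$ can be \emph{polynomial}, that is, $g(\eps)=O(\eps^{1/k})$.

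\subsection*{Related Work}

Barto and Kozik~\cite{BK16} proved that, unless $\mathrm P=\mathrm{NP}$, robust algorithms exist exactly for the languages of bounded width. Their loss is $O(\log\log(1/\eps)/\log(1/\eps))$. Little more is possible in this generality, because {\sc Horn 3-Sat} requires loss $\Omega(1/\log(1/\eps))$ under the UGC~\cite{GZ12}. In contrast, {\sc 2-Sat} and {\sc Unique Games} over a fixed domain have loss $O(\sqrt\eps)$~\cite{CMM06,CMM09}.

Dalmau and Krokhin~\cite{DK13} asked which languages have polynomial loss. Their reductions show that such a language can simulate neither linear equations nor {\sc Horn 3-Sat}. For cores, this is the algebraic condition $\SD$, congruence join-semidistributivity. They also obtained polynomial loss for a family of languages of width one. The work closest to ours is that of Dalmau, Kozik, Krokhin, Makarychev, Makarychev and Opr\v{s}al~\cite{DKK19}. They proved that a near-unanimity (NU) polymorphism gives loss $O(\eps^{1/k})$ with $k=6|D|^r+7$, where $r$ is the largest arity in $\Gamma$, and with $k=6|D|+7$ for binary languages. They left two questions open: whether NU can be weakened to $\SD$, and whether $k$ can be made independent of $D$. Later work has treated promise problems and particular families of polymorphisms, such as the majorities of all odd arities and the pluralities~\cite{BGS23,BCG26}.

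A parallel gap exists for the decision problem. Bounded pathwidth duality, which places $\CSP\Gamma$ in NL~\cite{Dal05}, holds for NU languages~\cite{DK08,BKW12}, and for cores it implies $\SD$~\cite{LT09}. Larose and Tesson~\cite{LT09} conjectured that $\SD$ suffices. The conjecture is listed as open in~\cite{Bod26}.

\subsection*{Our Contribution}

We close both gaps, and we show that $k$ has to depend on $D$.

Like~\cite{DKK19}, we use a semidefinite program (SDP) to give each variable an increasing chain of sets of values, and we build a solution level by level. The difficulty is that a value fixed early must remain harmless when values of much smaller SDP weight are admitted later. An NU polymorphism guarantees this for every value. Without one it can fail, as it does for the value \emph{true} in {\sc Horn 3-Sat}. We formulate what is needed, a property we call \emph{firmness}, in terms of Brady's stable subalgebras~\cite{Bra22}.

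The main new step is to make an SDP solution firm before rounding it. We show that every failure of firmness gives rise to polymorphisms that behave like OR and AND gates. The OR gate amplifies the offending values. The AND gate, which is where $\SD$ is used, suppresses them when they are rare. A formula of polynomial size in these gates acts as a sharp threshold, and applying it to independent copies of the SDP solution makes the offending values either heavy or negligible. A constant number of such steps suffices. So, unlike in~\cite{BK16,DKK19}, polymorphisms are used in the algorithm as well as in its analysis.

\subsubsection*{Organization of the paper}

Section~\ref{sec:prelim} collects the background, Section~\ref{sec:main} states the results, and Section~\ref{sec:sdp} describes the relaxation. Section~\ref{sec:overview} presents the algorithm and the statements on which it rests. These are proved in Sections~\ref{sec:levels}--\ref{sec:full}. Sections~\ref{sec:lower} and~\ref{sec:duality} contain the lower bound and the duality theorem.

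\section{Preliminaries}\label{sec:prelim}

\subsection{CSPs}\label{sec:csp}

An instance $\cI$ of $\CSP\Gamma$ has a finite set $V$ of variables and a finite set of constraints $C=((x_1,\dots,x_j),R)$ with $R\in\Gamma$. The constraints have weights $w_C\ge0$ that sum to $1$. The instance is \emph{$(1-\eps)$-satisfiable} if some map $V\to D$ violates constraints of total weight at most $\eps$. A \emph{polymorphism} of $\Gamma$ is an operation on $D$ that preserves each relation of $\Gamma$ when applied coordinatewise. The \emph{core} of $\Gamma$ is its restriction to a smallest image of a unary polymorphism. Passing to the core changes the optimum of no instance.

We use the following standard reduction to binary relations. Let $r$ be the largest arity in $\Gamma$, and take $D^r$ as the new domain. For each constraint $C=((x_1,\dots,x_j),R)$ add a variable $z_C$, and replace $C$ by the $j$ constraints $((z_C,x_i),R_i)$ of weight $w_C/j$, where
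\[
R_i=\{(a,b)\in D^r\times D^r : (a_1,\dots,a_j)\in R,\ a_i=b_1\}.
\]
A $(1-\eps)$-satisfiable instance remains so. If an assignment for the new instance violates weight $\delta$, its first coordinates violate weight at most $r\delta$ in the old one. Polymorphisms of $\Gamma$, acting coordinatewise, preserve the relations $R_i$.

\subsection{Algebra}

A language \emph{satisfies $\SD$} if it has ternary polymorphisms $d_0,\dots,d_t$ with $d_0(x,y,z)=x$, $d_t(x,y,z)=z$ and
\begin{equation}\label{eq:sd}
\begin{aligned}
d_i(x,y,x)&=d_{i+1}(x,y,x),\quad d_i(x,y,y)=d_{i+1}(x,y,y) &&\text{for even } i<t,\\
d_i(x,x,y)&=d_{i+1}(x,x,y) &&\text{for odd } i<t.
\end{aligned}
\end{equation}
Fix such operations, and let $\mathbf D=(D;d_0,\dots,d_t)$. This algebra is idempotent, and its variety omits types 1, 2 and 5~\cite{HM88}. It therefore has bounded width, so satisfiability can be decided, and solutions found, in polynomial time~\cite{BK14}.

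Let $\cV$ be the class of finite algebras in the variety generated by $\mathbf D$. We identify algebras with their universes, write $K\le A$ for subalgebras in $\cV$, and write $\gen S$ for the subuniverse generated by $S$. For a tuple over $D$, or a set of such tuples, $\gen\cdot$ denotes the subuniverse of $\mathbf D$ generated by all the entries. A \emph{term map} is a map between powers of $D$ whose components are term operations of $\mathbf D$.

\subsection{Stable sets}

A non-empty subuniverse $E$ of an algebra is \emph{absorbing} if some term operation takes its value in $E$ whenever at most one argument is outside $E$. It is \emph{binary absorbing} if the term can be chosen binary. It is \emph{central} if it is absorbing and, for each $a\notin E$, the set $(\{a\}\times E)\cup(E\times\{a\})$ does not generate $(a,a)$.

By~\cite[Proposition~3.15.16]{Bra22}, $\mathbf D$ has a term reduct $\mathbf D^\circ$ of bounded width with the following property. In the class $\cV^\circ$ of finite algebras in the variety of $\mathbf D^\circ$, every binary absorbing subuniverse $E$ is \emph{strongly absorbing}: a term operation takes its value in $E$ as soon as one argument on which it depends lies in $E$. Each algebra in $\cV$ has a corresponding reduct in $\cV^\circ$. From now on, absorption and stability always refer to this reduct, and its subuniverses are called \emph{$\circ$-subuniverses}.

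A set $S$ is \emph{stable} in $A\in\cV^\circ$, written $S\prec A$, if there is a chain of non-empty $\circ$-subuniverses $A=S_0\supseteq\dots\supseteq S_j=S$ in which each $S_{i+1}$
\begin{enumerate}
\item[(i)] contains a binary absorbing subuniverse of $S_i$, or
\item[(ii)] is central in $S_i$, or
\item[(iii)] is a block of a congruence of $S_i$ whose quotient is polynomially complete and has no proper binary absorbing or central subuniverse.
\end{enumerate}
The relation $\prec$ is transitive. If $\{a\}\prec A$, we call $a$ a \emph{stable point} of $A$.

\begin{theorem}[Brady~{\cite[Theorem~3.15.18]{Bra22}}]\label{thm:brady}
The following hold in $\cV^\circ$.
\begin{enumerate}
\item[\rm(S1)] Every algebra has a stable point.
\item[\rm(S2)] Images and preimages of stable sets under surjective homomorphisms are stable.
\item[\rm(S3)] If $S,S'\prec A$ intersect, then $S\cap S'\prec S$.
\item[\rm(S4)] Stable subsets of $A$ that intersect pairwise have a non-empty, and hence stable, intersection.
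\end{enumerate}
\end{theorem}

In~\cite{Bra22}, (S1) is stated as the existence of a proper stable subset, and (S4) is stated for three sets. The forms above follow by induction. Brady's theory builds on Zhuk's strong subalgebras, from which we need one more fact.

\begin{theorem}[Zhuk~{\cite[Section~6.4 and Lemma~3.4]{Zhu21}}]\label{thm:zhuk}
Suppose that $M\in\cV^\circ$ has no proper binary absorbing subuniverse, and let $Z$ be a subdirect $\circ$-subuniverse of $M^2$. Then $\{a:\{a\}\times M\subseteq Z\}$ is empty or central in $M$.
\end{theorem}

For $K\le A$ in $\cV$, we say that $K$ is \emph{firm in $A$} if every stable point of $K$ is a stable point of every $C$ with $K\le C\le A$.

\section{Main results}\label{sec:main}

\begin{theorem}\label{thm:main}
If a constraint language $\Gamma$ satisfies $\SD$, then $\CSP\Gamma$ has a randomized polynomial-time robust algorithm with loss $O(\eps^{1/k})$, for some $k$ depending only on $\Gamma$.
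\end{theorem}

Together with the hardness results of~\cite{DK13,GZ12}, this answers the question of Dalmau and Krokhin.

\begin{corollary}
Assume the UGC and $\mathrm{NP}\not\subseteq\mathrm{BPP}$. Then $\CSP\Gamma$ has a randomized robust algorithm with polynomial loss if and only if the core of $\Gamma$ satisfies $\SD$.
\end{corollary}

A proof of the UGC has recently been announced~\cite{Ope26}. We keep it as a hypothesis, and use it only for lower bounds.

The value of $k$ produced by our proof is very large, and for NU languages the value in~\cite{DKK19} is better. The next theorem shows that no absolute constant will do. It also shows that the bound $6|D|+7$ for binary NU languages is optimal up to a constant factor.

\begin{theorem}\label{thm:lower}
For each $n\ge1$ there is a language of unary and binary relations on $2n+1$ elements that has a majority polymorphism and, assuming the UGC and $\mathrm{NP}\not\subseteq\mathrm{BPP}$, has no robust algorithm with loss $o(\eps^{1/(n+1)})$.
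\end{theorem}

A language has \emph{bounded pathwidth duality} if there is a number $w$ such that every unsatisfiable instance receives a homomorphism from an unsatisfiable instance of pathwidth at most $w$.

\begin{theorem}\label{thm:duality}
If $\Gamma$ satisfies $\SD$, then $\Gamma$ has bounded pathwidth duality.
\end{theorem}

By~\cite{Dal05}, it follows that the complement of $\CSP\Gamma$ is definable in linear Datalog and that $\CSP\Gamma$ is in NL.

\section{SDP relaxation}\label{sec:sdp}

Until the end of Section~\ref{sec:full}, $\Gamma$ is a binary language satisfying $\SD$, and $q=|D|$. By Section~\ref{sec:csp}, this is enough for Theorem~\ref{thm:main}.

We need the standard relaxation with tuples as values. An \emph{SDP solution $\mu$ over $D^n$} consists of a unit vector $\mathbf v_0$ and vectors $\bx_a$, for $x\in V$ and $a\in D^n$, such that
\[
\bx_a\cdot\by_b\ge0,\qquad \bx_a\cdot\bx_b=0\ \ (a\ne b),\qquad \textstyle\sum_a\bx_a=\mathbf v_0 .
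\]
Then $\mu_{xy}(a,b)=\bx_a\cdot\by_b$ is a probability distribution with marginals $\mu_x(a)=\|\bx_a\|^2$ and $\mu_y$. The \emph{cost} of a constraint $((x,y),R)$ is the $\mu_{xy}$-probability that $(a_i,b_i)\notin R$ for some $i$. The cost of $\mu$ is the weighted sum of the costs of the constraints. If each variable also has a \emph{list} $\Lambda_x\subseteq D^n$, we define the \emph{error} of $(\mu,\Lambda)$ in the same way, but also count the pairs with $a\notin\Lambda_x$ or $b\notin\Lambda_y$.

SDP solutions are closed under two constructions.
\begin{itemize}
\item For a term map $F\colon(D^n)^N\to D^{n'}$, the vectors $\sum_{F(a_1,\dots,a_N)=c}\bx_{a_1}\otimes\dots\otimes\bx_{a_N}$ form a solution $F(\mu)$. Its distributions are obtained by applying $F$ to $N$ independent samples. If all the samples satisfy a constraint, so does the result.
\item The vectors $n^{-1/2}\bigoplus_{i=1}^n\sum_{a:\,a_i=c}\bx_a$ form a solution over $D$, the \emph{flattening} of $\mu$. It corresponds to reading a uniformly random coordinate.
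\end{itemize}
The algorithm stores only the tables $\mu_{xy}$, that is, the Gram matrix, so the dimension of the tensor products does not matter.

We remove very small values of $\eps$ as in~\cite{DKK19}. Let $\cI$ be a $(1-\eps)$-satisfiable instance with $m$ constraints. Order the constraints by decreasing weight, and satisfy the longest satisfiable initial segment. This segment includes all constraints heavier than $\eps$, so the violated weight is at most $m\eps$, which is at most $\sqrt\eps$ when $\eps\le1/m^2$. The algorithm returns the better of this assignment and the one computed below, so we may assume that $\eps>1/m^2$.

Solve the relaxation over $D$ with additive error $1/m^2$, call the solution $\mu^0$, and let $\alpha$ be the larger of its cost and $1/m^2$. Then $1/m^2\le\alpha\le2\eps$. We may also assume that $\alpha$ is smaller than any given positive constant, since otherwise every assignment has the required loss. All constants depend only on $\Gamma$.

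\section{Overview of the proof of Theorem~\ref{thm:main}}\label{sec:overview}

\subsection{Patterns and realizations}

A \emph{pattern} in $\cI$ is a finite directed multigraph in which each vertex lies over a variable, and each edge carries a constraint $((x,y),R)$ and goes from a vertex over $x$ to a vertex over $y$. A \emph{realization} gives values to the vertices so that the relations on all edges hold. It is a realization \emph{in} a family of sets $B=(B_x)$ if the vertices over $x$ get values in $B_x$.

A \emph{path} is a pattern whose underlying graph is a path, possibly a single vertex, with a chosen beginning and end. Its edges may point either way. It is \emph{closed at $x$} if both ends lie over $x$. We write $p+p'$ for concatenation and $jp$ for $j$ copies of $p$. Fix $\omega\ge1$ such that the $\omega$-th power of every binary relation on $D$ is idempotent under composition.

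\subsection{The consistency notion}

An instance is \emph{firmly consistent} if each variable $x$ has non-empty subuniverses $B^1_x\subseteq\dots\subseteq B^{q+1}_x$ of $\mathbf D$ such that the following hold for all $x$ and all $i\le q$.
\begin{description}
\item[(PQ)] For all $a\in B^i_x$ and all paths $p,p'$ closed at $x$, the path $\omega(p+p')+p$ has a realization in $B^{i+1}$ with value $a$ at both ends.
\item[(F)] If $B^i_x=B^{i+1}_x$, then $B^i_x$ is firm in $B^{q+1}_x$.
\end{description}
Condition (PQ) is a version for paths of the condition $(\mathrm{IPQ})_n$ of~\cite{DKK19}, which derives from~\cite{Koz16}. Condition (F) takes the place of the NU polymorphism.

\begin{theorem}\label{thm:levels}
Every firmly consistent instance is satisfiable.
\end{theorem}

\subsection{Lists and gates}\label{sec:lists}

Call a list $\Lambda\subseteq D^n$ \emph{firm} if $\gen b$ is firm in $\gen\Lambda$ for every $b\in\Lambda$. We will make lists firm by deleting tuples and by appending coordinates to them. The new coordinates are computed by operations that satisfy
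\begin{equation}\label{eq:gate}
\begin{gathered}
u\wedge0=0\wedge u=0,\qquad u\wedge u=u,\\
u\vee0=0\vee u=u,\qquad u\vee(u\vee v)=u\vee v .
\end{gathered}
\end{equation}
These operations need not be associative, and longer conjunctions and disjunctions are bracketed arbitrarily. Note that $u\vee v=0$ only if $u=v=0$. Indeed, if $u\vee v=0$, then $u=u\vee(u\vee v)=0$, and so $v=0\vee v=0$.

\begin{proposition}\label{prop:gates}
Let $\cL$ be a set of lists in $D^n$, not all firm. There are numbers $e,\ell$, term maps
\[
0_b,\qquad T(b;b_1,\dots,b_\ell),\qquad u\wedge_bv,\qquad u\vee_bv
\]
with arguments $b,b_i\in D^n$ and $u,v\in D^e$ and values in $D^e$, and sets $X_{\Lambda,b}\subseteq\gen\Lambda^e$ for $b\in\Lambda\in\cL$, with the following properties.
\begin{enumerate}
\item[\rm(a)] $X_{\Lambda,b}\cap\gen b^e=\{0_b\}$.
\item[\rm(b)] $X_{\Lambda,b}$ is closed under $\wedge_b$ and $\vee_b$, which satisfy \eqref{eq:gate} on it with $0=0_b$.
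\item[\rm(c)] $T(b;b_1,\dots,b_\ell)\in X_{\Lambda,b}$ whenever $b_1,\dots,b_\ell\in\Lambda$.
\item[\rm(d)] Some $\Lambda\in\cL$ is \emph{active}, meaning that $T(b;b_1,\dots,b_\ell)\ne0_b$ for some tuples $b,b_1,\dots,b_\ell\in\Lambda$.
\end{enumerate}
\end{proposition}

Given these maps, we form a \emph{successor} $\Lambda'\subseteq D^{n+e}$ of a list $\Lambda\in\cL$ by declaring each $b\in\Lambda$ to be \emph{off}, \emph{on} or \emph{deleted}, and putting
\[
\Lambda'=\{(b,0_b): b\text{ is off}\}\cup\{(b,u): b\text{ is on},\ u\in X_{\Lambda,b}\setminus\{0_b\}\}.
\]
If $\Lambda$ is not active, all its tuples must be off. If $\Lambda$ is active, at least one must be on or deleted. In either case $\gen{\Lambda'}\subseteq\gen\Lambda$.

Let $\cL_0$ consist of all subsets of $D^q$. As long as $\cL_j$ contains a list that is not firm, fix maps as in Proposition~\ref{prop:gates} for $\cL_j$, and let $\cL_{j+1}$ consist of all successors of all lists in $\cL_j$.

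\begin{lemma}\label{lem:stop}
For some $s$, all lists in $\cL_s$ are firm.
\end{lemma}

\begin{proof}
Let the profile of a list be $(N_1,\dots,N_q)$, where $N_i$ counts its tuples $b$ with $|\gen b|=i$. The lexicographic order on profiles is a well-order. By (a), a tuple that is off is replaced by one tuple generating the same subuniverse, and a tuple that is on is replaced by tuples generating strictly larger ones. So an inactive list has a single successor, with the same profile, and an active list has finitely many successors, all with smaller profiles. By (d), the multiset of profiles of $\cL_j$ strictly decreases with $j$ in the multiset order, which is well-founded~\cite{DM79}.
\end{proof}

The sequence $\cL_0,\dots,\cL_s$ does not depend on the instance. The next proposition moves an SDP solution one step along it.

\begin{proposition}\label{prop:step}
There is a constant $c_0$ with the following property. Let $(\mu,\Lambda)$ be an SDP solution with lists in $\cL_j$, $j<s$, and error $\delta$, and let $0<\eta\le1/2$. In randomized time polynomial in the input size and $1/\eta$, one can compute $(\mu',\Lambda')$ such that
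\begin{enumerate}
\item[\rm(a)] each $\Lambda'_x$ is a successor of $\Lambda_x$;
\item[\rm(b)] the marginal of $\mu'_x$ on the old coordinates is $\mu_x$;
\item[\rm(c)] the expected error of $(\mu',\Lambda')$ is at most $\eta^{-c_0}\delta+c_0\eta$.
\end{enumerate}
\end{proposition}

Condition (PQ) comes from the following rounding step. When a variable is removed, all constraints on it are removed too.

\begin{proposition}\label{prop:round}
Let $\mu$ be an SDP solution over $D$ of cost $\delta$, and let $0<\theta\le1/2$. Call $a$ \emph{heavy} for $x$ if $\mu_x(a)\ge\theta$. Suppose that $E_x\subseteq D$ contains the heavy values for $x$ and that $\mu_x(D\setminus E_x)\le\zeta$. In randomized polynomial time one can remove variables and constraints, losing expected weight $O(\theta+(\delta+\zeta)/\theta^5)$, so that the remaining instance has the following property. If $a$ is heavy for $x$ and $p,p'$ are closed at $x$, then $\omega(p+p')+p$ has a realization in $E$ with value $a$ at both ends.
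\end{proposition}

\subsection{The algorithm}\label{sec:alg}

Let $n$ be the length of the tuples in the lists of $\cL_s$. The values of $\eta$ and the thresholds $\theta_1>\dots>\theta_{q+1}$ are fixed powers of $\alpha$, specified in Section~\ref{sec:analysis}. Start with $\mu^0$ and $A^0_x=D$.

\medskip\noindent\textbf{Step 1.}\quad For $i=1,\dots,q$ do the following. Form the solution over $D^q$ given by $q$ independent samples of $\mu^{i-1}$, with lists $(A^{i-1}_x)^q\in\cL_0$. Apply Proposition~\ref{prop:step} to it $s$ times, obtaining $(\lambda^i,\Lambda^i)$ with firm lists. Let $\mu^i$ be the flattening of $\lambda^i$, and let $A^i_x=\gen{\Lambda^i_x}$.

\medskip\noindent\textbf{Step 2.}\quad Remove every variable $x$ such that $\lambda^i_x(D^n\setminus\Lambda^i_x)\ge\theta_{q+1}$ for some $i$.

\medskip\noindent\textbf{Step 3.}\quad For $i=1,\dots,q+1$, let $B^i_x=\gen{\{a:\mu^{i-1}_x(a)\ge\theta_i\}}$.

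\medskip\noindent\textbf{Step 4.}\quad For $i=1,\dots,q$, apply Proposition~\ref{prop:round} to $\mu^i$ with $\theta=\theta_i/n$ and $E=B^{i+1}$.

\medskip\noindent\textbf{Step 5.}\quad Find a solution of the remaining instance, and give arbitrary values to the removed variables.

\medskip
We will show that the instance in step 5 is firmly consistent, so that it has a solution by Theorem~\ref{thm:levels}.

\section{Proof of Theorem~\ref{thm:levels}}\label{sec:levels}

The induction on levels follows~\cite{DKK19}. Within a level we work with stable sets, in the spirit of~\cite[Section~3.15]{Bra22}.

For each variable $x$, choose $i\le q$ with $B^i_x=B^{i+1}_x$ and call it the \emph{level} of $x$. Let $V^i$, $V^{<i}$ and $V^{\le i}$ be the sets of variables whose level is $i$, less than $i$ and at most $i$. We define an assignment $\sol$ on $V^1,V^2,\dots$ in turn, so that the following holds.
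\begin{description}
\item[$(H_i)$] If $x$ has level $j\le i$, then $\sol(x)$ is a stable point of $B^j_x$. Every path with both ends over $V^{\le i}$ has a realization in $B^{i+1}$ that agrees with $\sol$ at the two ends.
\end{description}
Condition $(H_0)$ is vacuous, and $(H_q)$, applied to single edges, says that $\sol$ is a solution. Assume $(H_{i-1})$. For the rest of this section all realizations are in $B^{i+1}$.

\subsection{Trees and marks}

An \emph{$i$-tree} is a pattern whose underlying graph is a tree in which all vertices of degree at least three lie over $V^i$.

\begin{lemma}\label{lem:extend}
Let $p$ be a path in an $i$-tree. Every realization of $p$ whose two end values lie in the sets $B^i$ extends to the whole tree.
\end{lemma}

\begin{proof}
Apply (PQ) to a path followed by its reverse. This shows that every path beginning over $x$ has a realization starting at any given $a\in B^i_x$. Use this to prolong the realization of $p$ from each end to a leaf. If some vertices remain, there is a path through them that starts at an already realized vertex of degree at least three and ends at a leaf. Its starting vertex lies over some $x\in V^i$, so its value is in $B^{i+1}_x=B^i_x$, and the realization extends along the path. Repeat until no vertices remain.
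\end{proof}

A \emph{mark} is either a pair $(x,\{\sol(x)\})$ with $x\in V^{<i}$, or a pair $(x,S)$ with $x\in V^i$ and $S\prec B^i_x$. A set of marks is \emph{compatible} if, for any two of its members $(x,S)$ and $(y,S')$, possibly equal, every path from $x$ to $y$ has a realization beginning in $S$ and ending in $S'$. The marks of the first kind form a compatible set by $(H_{i-1})$. Extend it to a maximal compatible set $\cM$. A realization \emph{respects} $\cM$ if, for each $(x,S)\in\cM$, all vertices over $x$ have values in $S$.

\begin{lemma}\label{lem:respect}
In the algebra $P$ of all realizations of an $i$-tree, those that respect $\cM$ form a non-empty stable set.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:extend}, the projection of $P$ to a vertex $v$ over $x$ is a subalgebra between $B^i_x$ and $B^{i+1}_x$. For a mark $(x,S)$, the set $S$ is stable in this projection. For $x\in V^i$ this holds by definition, and for $x\in V^{<i}$ it holds by (F). By (S2), the realizations whose value at $v$ is in $S$ form a stable subset of $P$. Any two such subsets intersect, by compatibility and Lemma~\ref{lem:extend}. Now apply (S4).
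\end{proof}

For $x\in V^i$, consider an $i$-tree with a root over $x$. The root values of its realizations that respect $\cM$ form a stable subset of $B^i_x$. Gluing two such trees at their roots gives another one and intersects these subsets. So there is a least such subset $S_x$, attained by some tree $T_x$. The one-vertex tree shows that $S_x\subseteq S$ for every $(x,S)\in\cM$.

Adding all the marks $(x,S_x)$ to $\cM$ preserves compatibility. To see this for a given path, attach $T_x$ to each end that lies over some $x\in V^i$, and apply Lemma~\ref{lem:respect}. By maximality, $(x,S_x)\in\cM$ for all $x\in V^i$.

\subsection{Finishing the proof}

It suffices to show that each $S_x$ is a singleton, because its element can then be taken as $\sol(x)$, and compatibility gives $(H_i)$.

Let $p$ be a path from $x\in V^i$ to $y\in V^i$. For $S\subseteq S_x$, let $S+p$ be the set of end values of the realizations of $p$ that begin in $S$ and respect $\cM$. The realizations that respect $\cM$ form a $\circ$-subuniverse projecting onto $S_x$ and onto $S_y$. Hence $S\prec S_x$ implies $S+p\prec S_y$, by (S2).

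Suppose that some $S_x$ is not a singleton. By (S1), there are then pairs $(x,S)$ with $x\in V^i$, $S\prec S_x$ and $S\ne S_x$. Preorder these pairs by putting $(x,S)\le(y,S')$ if $S'=S+p$ for some path $p$ from $x$ to $y$. Let $\mathcal K$ be a maximal equivalence class. It is disjoint from $\cM$, so we obtain a contradiction by showing that $\cM\cup\mathcal K$ is compatible.

A mark $(x,S)\in\mathcal K$ is compatible with the marks in $\cM$, since $S\subseteq S_x$. Now let $(x,S),(y,S')\in\mathcal K$, take a path from $x$ to $y$, and let $S''$ be the result of propagating $S$ along it. We must show that $S''$ meets $S'$. This is clear if $S''=S_y$. Otherwise $(y,S'')\in\mathcal K$, so there are paths $p,p'$ closed at $y$ with $S'+p=S''$ and $S''+p'=S'$.

Let $a$ be a stable point of $S'$, and let $\gamma=\omega(p+p')+p$. Among the realizations of $\gamma$, consider those that begin at $a$, those that end at $a$, and those that respect $\cM$. These three sets are stable. The first two intersect by (PQ), and each of them meets the third because $a\in S_y$. By (S4) they have a common element. Thus $a\in S'+\gamma=S''$, as required. \qed

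\section{Proof of Proposition~\ref{prop:gates}}\label{sec:gates}

We first construct gates for a single pair $K\le A$ in $\cV$ such that $K$ is not firm in $A$. A \emph{polynomial map} is a map between powers of $A$ whose components are given by terms with constants \emph{from $K$}. Such a map sends tuples over $K$ to tuples over $K$.

\subsection{An amplifier}

\begin{lemma}\label{lem:hered}
Let $C\in\cV^\circ$.
\begin{enumerate}
\item[\rm(a)] Every stable point of $C$ lies in every binary absorbing subuniverse of $C$.
\item[\rm(b)] Let $M\prec C$, and let $C'$ be a $\circ$-subuniverse of $C$ that contains a stable point of $M$. If $\beta\in M\cap C'$ is a stable point of $C'$, then it is a stable point of $M\cap C'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $E$ be binary absorbing. We show that $E$ meets every member of a chain $C=S_0\supseteq S_1\supseteq\cdots$ as in the definition of stability. If $E\cap S_i$ is non-empty, it is binary absorbing in $S_i$, and so strongly absorbing. In cases (i) and (ii), $S_{i+1}$ contains an absorbing subuniverse $E'$ of $S_i$. Evaluate the absorbing term with an element of $E\cap S_i$ in an essential position and elements of $E'$ elsewhere. The value is in $E\cap E'$. In case (iii), the image of $E\cap S_i$ in the quotient is binary absorbing, so $E$ meets every block.

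(b) Take a chain from $C$ to $M$, and let $c\in C'$ be a stable point of $M$. Assume inductively that $\beta$ is stable in $S_i\cap C'$. By (S3), it is enough to show that $S_{i+1}\cap C'\prec S_i\cap C'$. In case (i), the binary absorbing subuniverse contains $c$ by (a), so its intersection with $C'$ is binary absorbing in $S_i\cap C'$. In case (ii), $S_{i+1}\cap C'$ is central in $S_i\cap C'$ directly from the definition. In case (iii), restrict the quotient map to $S_i\cap C'$. By (S2), the image of $\beta$ is stable in the image of this map, and its preimage $S_{i+1}\cap C'$ is stable too.
\end{proof}

\begin{lemma}\label{lem:amp}
There are a number $j$, distinct tuples $0\in K^j$ and $a\in A^j$, and polynomial maps $\rho\colon A^j\to A^j$ and $v\colon A^j\times A^j\to A^j$ such that
\[
\rho(K^j)=\{0\},\qquad \rho(a)=a,\qquad v(a,0)=v(0,a)=a .
\]
\end{lemma}

\begin{proof}
Choose a stable point $\beta$ of $K$ that witnesses the failure of firmness, and a minimal $C$ with $K\le C\le A$ in which $\beta$ is not stable. Let $M$ be the least stable subset of $C$ containing $\beta$. Let $Z$ be the $\circ$-subuniverse of $M^2$ generated by $(M\times\{\beta\})\cup(\{\beta\}\times M)$, and put
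\[
N=\{c:(c,c)\in Z\},\qquad C'=\gen{K\cup N}.
\]
If $c$ is a stable point of $M$, then $\{c':(c,c')\in Z\}$ is stable in $M$ by (S2). It contains $\beta$, so it equals $M$. Thus $N$ contains all stable points of $M$.

We claim that $C'=C$. Otherwise $\beta$ is stable in $C'$ by minimality, and hence in $M\cap C'$ by Lemma~\ref{lem:hered}(b). Suppose that $M$ has a proper binary absorbing subuniverse $E$. Then $E$ is stable, so $\beta\notin E$. But $E$ contains a stable point of $M$, so $E\cap C'$ is non-empty and binary absorbing in $M\cap C'$. This contradicts Lemma~\ref{lem:hered}(a). Hence Theorem~\ref{thm:zhuk} applies to $Z$. The set $\{c:\{c\}\times M\subseteq Z\}$ contains $\beta$ and is stable, so it equals $M$. Then $N=M$ and $M\cap C'=M$. So $\beta$ is stable in $M$, and therefore in $C$. This contradiction proves the claim.

Let $a\in A^j$ list the elements of $N$, and let $0=(\beta,\dots,\beta)$. We have $a\ne0$ because $C\ne K$. Let $P\in\cV$ be the algebra of all polynomial maps $A^j\to A$. For $b\in K^j$, evaluation at $b$ maps $P$ onto $K$, so $\{g:g(b)=\beta\}\prec P$. All these sets contain the constant map $\beta$, so their intersection $G$ is stable in $P$. By the claim, evaluation at $a$ maps $P$ onto $C$. The image of $G$ is stable in $C$ and contains $\beta$, so it contains $M$. Thus for every $c\in M$ there is a polynomial map $g_c$ with
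\[
g_c(K^j)=\{\beta\},\qquad g_c(a)=c .
\]
Put $\rho=(g_c)_{c\in N}$. For $c\in N$, write $(c,c)$ as a term $f$ applied to pairs $(c_1,\beta),(c_2,\beta),\dots$ and $(\beta,c'_1),(\beta,c'_2),\dots$ from $M^2$. Let the corresponding component of $v(y,z)$ be $f(g_{c_1}(y),g_{c_2}(y),\dots,g_{c'_1}(z),g_{c'_2}(z),\dots)$. It takes the value $c$ at both $(a,0)$ and $(0,a)$.
\end{proof}

\subsection{The gates for one pair}

\begin{lemma}\label{lem:gate}
There are a set $X\subseteq A^e$, a tuple $0\in X\cap K^e$, and polynomial maps $\rho\colon A^e\to A^e$, $T\colon A^\ell\to X$ and $\wedge,\vee\colon A^e\times A^e\to A^e$ with the following properties. The map $\rho$ is the identity on $X$ and sends $K^e$ to $0$. The map $T$ takes a value other than $0$. The maps $\wedge$ and $\vee$ preserve $X$ and satisfy \eqref{eq:gate} on it.
\end{lemma}

\begin{proof}
We pass twice to an idempotent map with smallest image, a device from tame congruence theory~\cite{HM88}.

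\medskip\noindent\emph{First retraction.}
Take $0,a,v$ from Lemma~\ref{lem:amp}. Among the polynomial maps with $\rho(K^j)=\{0\}$ and $\rho(a)=a$, choose one whose image $U$ has the least size. Replacing $\rho$ by a power, we may assume that it is idempotent.

By an \emph{operation} we now mean the restriction to a power of $U$ of a map $\rho\circ f$, with $f$ polynomial. The operations form a clone on $U$ that includes the constant $0$, and all of them send $(0,\dots,0)$ to $0$. The operations $\rho\circ d_i$ satisfy \eqref{eq:sd}. A unary operation that fixes $a$ is a permutation of $U$ by the choice of $\rho$, and its inverse, being one of its powers, is an operation. This applies to $\pi_1=\rho v(\cdot,0)$ and $\pi_2=\rho v(0,\cdot)$. So the operation $y+z=\rho v(\pi_1^{-1}y,\pi_2^{-1}z)$ satisfies
\[
y+0=0+y=y .
\]

Let $W$ be minimal among the subsets of $U$ that are closed under all operations and contain the image of a non-constant operation. The set $U$ itself is such a subset. By minimality that image generates $W$, so each $w\in W$ is a value of an operation $T_w$ whose image lies in $W$.

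Let $1\in W^r$ list the elements of $W$, and write $0$ also for $(0,\dots,0)\in W^r$. Operations act on $W^r$ coordinatewise. Call a map between powers of $W$ \emph{admissible} if its components are operations. Admissible maps send zero to zero. We need the following fact.
\begin{itemize}
\item[$(*)$] If a unary operation $g$ is not identically $0$ on $W$, then $h(g(1))=1$ for some admissible $h\colon W^r\to W^r$.
\end{itemize}
Indeed, if $g(w)\ne0$, then $g\circ T_w$ is non-constant and its image lies in $g(W)$. So $g(W)$ generates $W$, by minimality.

\medskip\noindent\emph{Conjunction.}
We find an admissible binary map $\sqcap$ on $W^r$ with $y\sqcap0=0\sqcap y=0$ for all $y$, and $1\sqcap1=1$. Put $f_i(y,z)=\rho d_i(y,z,0)$, so that $f_0(y,z)=y$ and $f_t(y,z)=0$. By \eqref{eq:sd}, for odd $i$ the operations $f_i$ and $f_{i+1}$ agree when $y=z$. For even $i$ they agree on the \emph{axes}, that is, when $y=0$ or $z=0$.

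Let $i$ be the largest index such that $f_i(y,y)$ is not identically $0$ on $W$. Then $i<t$, $i$ is even, and $f_{i+1}(y,y)=0$ on $W$. By $(*)$, choose $h$ with $h(f_i(1,1))=1$. If $f_{i+1}$ vanishes on both axes of $W^2$, then so does $f_i$, and we take $y\sqcap z=h(f_i(y,z))$.

Otherwise let $g$ be $f_{i+1}$, with its arguments exchanged if necessary, so that on $W$ we have $g(y,y)=0$, while $g(y,0)$ is not identically $0$. By $(*)$, choose $h'$ with $h'(g(1,0))=1$, and put
\[
y\sqcap z=h'\Bigl(g\bigl(h(f_i(y,z)),\,h(f_{i+1}(y,z))\bigr)\Bigr).
\]
On the axes the two arguments of $g$ are equal, so the value is $0$. At $(1,1)$ the value is $h'(g(1,0))=1$.

\medskip\noindent\emph{Disjunction.}
Next we find an admissible $\sqcup$ with $1\sqcup0=0\sqcup1=1\sqcup1=1$. Let
\[
f(y,z)=y+(y+(\dots+(y+z)\dots)),
\]
with the positive number of repetitions chosen so that $f(y,f(y,z))=f(y,z)$. We have $f(0,z)=z$. Put $g(y)=f(y,0)$.

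If $g$ is not identically $0$ on $W$, choose $h$ with $h(g(1))=1$, and let $y\sqcup z=h(f(y,g(z)))$. This works because $f(1,0)$, $f(0,g(1))$ and $f(1,g(1))$ all equal $g(1)$.

Otherwise, the outermost sum in $g$ gives a unary operation $g'$ with $y+g'(y)=0$ on $W$. Let $y\sqcup z=(y+g'(y\sqcap z))+z$. Its values at $(1,0)$, $(0,1)$ and $(1,1)$ are $(1+0)+0$, $(0+0)+1$ and $0+1$, and all of them equal $1$.

\medskip\noindent\emph{Second retraction.}
Choose an idempotent admissible map $\sigma\colon W^r\to W^r$ that fixes $1$ and whose image $X$ has the least size. As before, an admissible map that fixes $1$ and sends $X$ into $X$ permutes $X$, and the inverse permutation is admissible.

In particular, $\pi(y)=\sigma(y\sqcap y)$ permutes $X$. Put $y\wedge z=\pi^{-1}\sigma(y\sqcap z)$. This gives the identities for $\wedge$ in \eqref{eq:gate}.

Iterate $\sigma(y\sqcup z)$ in its second argument to obtain a map $F$ with $F(y,F(y,z))=F(y,z)$ on $X$. The three equations for $\sqcup$ give $F(1,0)=F(0,1)=1$. So $F(0,\cdot)$ is an idempotent permutation of $X$, that is, the identity, and $\tau=F(\cdot,0)$ is a permutation of $X$ fixing $0$. Put $y\vee z=F(\tau^{-1}y,z)$. This gives the identities for $\vee$.

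Finally, regard $X$ as a subset of $A^e$ with $e=jr$, and let $\rho$ act on each of the $r$ blocks. Admissible maps are restrictions of polynomial maps. Let $T$ apply $\rho$ to blocks of its input, then the operations $T_w$, $w\in W$, to disjoint sets of the results, and then $\sigma$. Its image lies in $X$ and contains $1\ne0$.
\end{proof}

\subsection{Finishing the proof}

Let $\cL$ be as in Proposition~\ref{prop:gates}. Let $A$ be the product of the algebras $\gen\Lambda$ over all pairs $(\Lambda,b)$ with $b\in\Lambda\in\cL$. For $i\le n$, let $\kappa_i\in A$ have the $i$-th entry of $b$ in coordinate $(\Lambda,b)$, and let $K\le A$ be generated by $\kappa_1,\dots,\kappa_n$. The projection of $K$ to the coordinate $(\Lambda,b)$ is $\gen b$.

For some $(\Lambda,b)$, a stable point $\beta_0$ of $\gen b$ is not stable in some $C_0$ with $\gen b\le C_0\le\gen\Lambda$. By (S1) and (S2), $K$ has a stable point $\beta$ that projects to $\beta_0$. By (S2), $\beta$ is not stable in the preimage of $C_0$ in $A$. So $K$ is not firm in $A$, and Lemma~\ref{lem:gate} applies.

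The tuple $0$ and the maps of that lemma are given by terms with parameters $\kappa_1,\dots,\kappa_n$. Substituting the entries of $b$ for these parameters gives their action in the coordinate $(\Lambda,b)$. This defines term maps $0_b$, $\rho_b$, $T_b$, $\wedge_b$ and $\vee_b$. Let $X_{\Lambda,b}$ be the projection of $X$. Identities pass to projections, which gives (b). Property (a) holds because $\rho_b$ is the identity on $X_{\Lambda,b}$ and sends $\gen b^e$ to $0_b$.

Each $T_b$ sends tuples over $\gen\Lambda$ into $X_{\Lambda,b}$, and for some $(\Lambda,b)$ we have $T_b(c)\ne0_b$ for a tuple $c$ over $\gen\Lambda$. Write $c=F(b_1,\dots,b_\ell)$, where $F$ is a term map, $b_1,\dots,b_\ell\in\Lambda$, and $\ell$ now denotes the number of these tuples. Then $T(b;b_1,\dots,b_\ell)=T_b(F(b_1,\dots,b_\ell))$ satisfies (c) and (d). \qed

\section{Full proof of Theorem~\ref{thm:main}}\label{sec:full}

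\subsection{A sharp threshold}

The next lemma is a variant of Valiant's amplification by monotone formulas~\cite{Val84}. We choose the layers at random so that no input distribution stays near the threshold.

\begin{lemma}\label{lem:threshold}
Fix an integer $Q\ge2$, and let $0<\eta\le1/2$. One can efficiently sample a read-once formula $\Phi$ in $\wedge$ and $\vee$, of size $\eta^{-O(1)}$, with the following property. Let $X$ be a set of at most $Q$ elements with operations satisfying \eqref{eq:gate}. Give $\Phi$ independent, identically distributed inputs from $X$, and let $p$ and $p_\Phi$ be the probabilities that an input and the output are non-zero. Then
\[
\mathbb E_\Phi\min(p_\Phi,1-p_\Phi)\le3\eta,
\]
and if $p\ge\eta$, then $p_\Phi>1/2$ for every $\Phi$.
\end{lemma}

\begin{proof}
We build $\Phi$ in layers. Each layer is applied to independent copies of the previous output, and we follow the probability $p$ of a non-zero value. A disjunction of $j$ copies changes it to $1-(1-p)^j$. A conjunction of two copies is non-zero only if both are, and it is non-zero if they are equal and non-zero. So the disjunction $F_j$ of $j$ such conjunctions changes $p$ to a number $p'$ with
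\[
1-\exp(-jp^2/Q)\le p'\le jp^2 .
\]
Let $j_1=4Q$ and $j_2=4Qj_1^2$. Call $p$ \emph{high} if $p\ge1/2$, and \emph{low} if $p\le1/(2j_2)$. Both $F_{j_1}$ and $F_{j_2}$ keep high values high and at least halve low values. If $p\ge1/(2j_1)$, then $F_{j_2}$ makes it high. If $p\le1/(2j_1)$, then $F_{j_1}$ at least halves it, so the composition $G$ of $\lceil\log_2j_2\rceil$ layers $F_{j_1}$ makes it low.

Put $h=2\lceil\log_2(1/\eta)\rceil$. The formula $\Phi$ consists of the following, in order:
\begin{enumerate}
\item a disjunction of $\lceil1/\eta\rceil$ copies;
\item $h$ layers, each chosen independently and uniformly from $\{G,F_{j_2}\}$;
\item $h$ layers $F_{j_2}$;
\item a disjunction of $h$ copies.
\end{enumerate}
Its size is $\eta^{-O(1)}$. With probability at least $1-2^{-h}$, the value is high or low after part~2. In that case $p_\Phi\ge1-2^{-h}$ or $p_\Phi\le h2^{-h}$. The expectation is therefore at most $(h+1)2^{-h}\le3\eta$. If $p\ge\eta$, the value is high after part~1, and $p_\Phi\ge1-2^{-h}>1/2$.
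\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}

Take the maps fixed for $\cL_j$. Sample $\Phi$ from Lemma~\ref{lem:threshold}, with $Q=q^e$ and with $\eta^\ell$ in place of $\eta$. Define a term map $F$ as follows. Its arguments are a tuple $b$ and, for each input of $\Phi$, a separate group of tuples $b_1,\dots,b_\ell$. It feeds the values $T(b;b_1,\dots,b_\ell)$ into $\Phi$, evaluates $\Phi$ using $\wedge_b$ and $\vee_b$ to obtain $u$, and returns $(b,u)$. The number of argument tuples is $N=\eta^{-O(1)}$. Let $\mu'=F(\mu)$. Property (b) is immediate.

If $\Lambda_x$ is not active, declare all its tuples off. Then $F$ maps tuples from $\Lambda_x$ into $\Lambda'_x$.

Suppose that $\Lambda_x$ is active. Let $\nu$ be $\mu_x$ conditioned on $\Lambda_x$, or any distribution on $\Lambda_x$ if $\mu_x(\Lambda_x)=0$. For $b\in\Lambda_x$, let $p_b$ be the probability that $u\ne0_b$ when the first argument of $F$ is $b$ and the others are drawn from $\nu$. Delete $b$ if $\nu(b)<\eta$. Otherwise declare $b$ on if $p_b>1/2$, and off if $p_b\le1/2$. If nothing is deleted, then for some $b$ an input of $\Phi$ is non-zero with probability at least $\eta^\ell$, and this $b$ is on. So we have defined a successor $\Lambda'_x$, which proves (a).

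When all arguments are drawn from $\nu$, the output of $F$ is outside $\Lambda'_x$ with probability at most
\[
|\Lambda_x|\,\eta+\sum_b\nu(b)\min(p_b,1-p_b).
\]
The expectation of this over $\Phi$ is $O(\eta)$, by Lemma~\ref{lem:threshold} applied to the sets $X_{\Lambda_x,b}$. Now consider a constraint on $x,y$. If the new pair is counted in the error, then either one of the $N$ old pairs was counted, or all old tuples are in their lists and one of the two new tuples is not. So the expected error is at most $N\delta+O(\eta)$, which proves (c).

To compute $\mu'_{xy}$, condition on the first pair of tuples and compute the joint distribution of the two values at each gate of $\Phi$, from the inputs up. The formula is read-once and the tables have constant size, so this takes $O(N)$ arithmetic operations and increases bit lengths by a factor $O(N)$. The numbers $p_b$ are computed in the same way. \qed

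\subsection{Proof of Proposition~\ref{prop:round}}

We perturb the SDP weights by a Gaussian, as in~\cite{CMM09}, and compare them on a randomly shifted grid, as in~\cite{BK16,DKK19}. Let $\mathbf g$ be a standard Gaussian vector, and let $\tau$ be uniform in $[0,1)$. For $S\subseteq E_x$, put $\bx_S=\sum_{a\in S}\bx_a$ and
\[
\phi(x,S)=\mu_x(S)+\theta^3\,\mathbf g\cdot\bx_S,\qquad
\operatorname{rk}(x,S)=\lfloor\phi(x,S)/\theta^5+\tau\rfloor .
\]
The function $\phi$ is additive in $S$. In this proof, $S+p$ is the set of end values of the realizations of $p$ in $E$ that begin in $S$.

Remove a variable $x$ if $\phi(x,\{a\})<\theta^5$ for some heavy $a$, or if $|\phi(x,S)-\phi(x,S')|<\theta^5$ for two sets whose symmetric difference contains a heavy value. The first event has probability $O(\theta^5)$ by Chebyshev's inequality. The second has probability $O(\theta^{3/2})$, because the difference is Gaussian with standard deviation at least $\theta^{7/2}$.

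Remove a constraint $C$ if propagating some set along it, in either direction, decreases the rank. To bound the probability of this, suppose that $S\subseteq E_x$ propagates to $S'\subseteq E_y$. Put $\xi=\mu_{xy}(S\times(D\setminus S'))$ and $d=\|\bx_S-\by_{S'}\|$. Then $\xi\le\operatorname{cost}(C)+\zeta$ and $d^2=\xi+\mu_{xy}((D\setminus S)\times S')$. Hence, for a standard normal variable $G$,
\[
\phi(x,S)-\phi(y,S')=2\xi-d^2+\theta^3d\,G\le2\xi+\theta^6G^2/4 .
\]
Averaging over $\tau$ and then over $\mathbf g$, the rank decreases with probability at most $(2\xi+\theta^6/4)/\theta^5$. There is a constant number of sets $S$, so the expected weight removed is as claimed.

In the remaining instance, ranks do not decrease along paths. Let $a$ be heavy for $x$, let $p,p'$ be closed at $x$, and put $\gamma=\omega(p+p')$ and $S=\{a\}+\gamma$. By the choice of $\omega$ we have $S+\gamma=S$, and so $(S\cup\{a\})+\gamma=S$. If $a\notin S$, then $\phi(x,S\cup\{a\})\ge\phi(x,S)+\theta^5$, and the rank would decrease along $\gamma$. So $a\in S$. The sets $S$ and $S+p$ propagate to each other, so they have the same rank. Their values of $\phi$ then differ by less than $\theta^5$, so they contain the same heavy values. Thus $a\in S+p=\{a\}+\gamma+p$. \qed

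\subsection{Analysis of the algorithm}\label{sec:analysis}

\emph{Parameters.}
The error of $(\mu^i,A^i)$ is at most that of $(\lambda^i,\Lambda^i)$, and taking $q$ samples multiplies it by at most $q$. If the expected error is $O(\alpha^c)$ before an application of Proposition~\ref{prop:step}, we use $\eta=\alpha^{c/(c_0+1)}$, and the expected error afterwards is $O(\alpha^{c/(c_0+1)})$. There are $qs$ applications. So there is a constant $c>0$ such that every $(\lambda^i,\Lambda^i)$ has expected error $O(\alpha^c)$. Define $\theta_1,\dots,\theta_{q+2}$ by
\[
\theta_{i+1}=\theta_i^{\,q+5},\qquad\theta_{q+2}=\alpha^c .
\]
As $\alpha$ is small, we may assume that $\theta_1\le1/(2nq^n)$. Since $1/\alpha\le m^2$, the algorithm runs in polynomial time.

\medskip\noindent\emph{Removed weight.}
By Markov's inequality, step 2 removes expected weight $O(\alpha^c/\theta_{q+1})=O(\theta_1)$. In step 4, the set $B^{i+1}_x$ contains every $a$ with $\mu^i_x(a)\ge\theta_{i+1}$, and $\theta_{i+1}\le\theta_i/n$. So Proposition~\ref{prop:round} applies with $\zeta=q\theta_{i+1}$, and it removes expected weight
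\[
O\bigl(\theta_i+(\alpha^c+\theta_{i+1})/\theta_i^5\bigr)=O(\theta_1).
\]
The total is $O(\theta_1)=O(\eps^{1/k})$, where $k=(q+5)^{q+1}/c$.

\medskip\noindent\emph{Condition (PQ).}
The sets $B^1_x$ are non-empty because $\theta_1\le1/q$. Proposition~\ref{prop:step}(b) gives $\mu^i_x(a)\ge\mu^{i-1}_x(a)/n$. So the generators of $B^i_x$ have $\mu^i_x$-mass at least $\theta_i/n$. It follows that $B^i_x\subseteq B^{i+1}_x$ and, by Proposition~\ref{prop:round}, that (PQ) holds for the generators. For fixed $p,p'$, the values $a$ that satisfy the conclusion of (PQ) form a subuniverse. So (PQ) holds on all of $B^i_x$.

\medskip\noindent\emph{Condition (F).}
Let $x$ be a remaining variable. By step 2, every $a$ with $\mu^q_x(a)\ge\theta_{q+1}$ is an entry of a tuple in $\Lambda^q_x$. Hence $B^{q+1}_x\subseteq A^q_x\subseteq A^i_x$ for all $i\le q$.

Take a tuple in $D^q$ whose entries are exactly the generators of $B^i_x$. At the beginning of round $i$ of step 1, it has probability at least $\theta_i^q$. So it has an extension $b\in D^n$ with
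\[
\lambda^i_x(b)\ge\theta_i^q/q^n\ge n\theta_{i+1}.
\]
By step 2 we have $b\in\Lambda^i_x$, so $\gen b$ is firm in $A^i_x$. Each entry of $b$ has $\mu^i_x$-mass at least $\theta_{i+1}$, so $B^i_x\subseteq\gen b\subseteq B^{i+1}_x$. If $B^i_x=B^{i+1}_x$, this set equals $\gen b$, and it is firm in $B^{q+1}_x$.

The instance in step 5 is thus firmly consistent, and it is satisfiable by Theorem~\ref{thm:levels}. This proves Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

The language is modelled on the examples of large pathwidth in~\cite{DK08}, and the geometrically growing weights on the integrality gap for {\sc Horn 3-Sat} in~\cite{GZ12}.

Let $D=\{0,\pm1,\dots,\pm n\}$. The language consists of $D\setminus\{0\}$ and, for $1\le i\le n$, the relation
\[
S_i=\{(a,b): |a|<i\text{ or }a=b\}
\]
and the graph $N_i$ of the transposition of $i$ and $-i$. Let $f(a_1,a_2,a_3)$ be the repeated argument if there is one, and otherwise the first argument of least absolute value. This majority operation preserves $D\setminus\{0\}$ and each $N_i$. To see that it preserves $S_i$, take $(a_j,b_j)\in S_i$ for $j=1,2,3$ with $|f(a_1,a_2,a_3)|\ge i$. Either two of the $a_j$ equal this value, and then so do two of the $b_j$, or all $|a_j|\ge i$, and then $b_j=a_j$ for all $j$. In both cases $f(b_1,b_2,b_3)=f(a_1,a_2,a_3)$.

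\medskip\noindent\emph{The instance.}
Let $L\ge2$. Take a variable $y$ with the constraint $y\ne0$. For each $i$ and each sign $\sigma$, take a sequence of variables $x^{i,\sigma}_0=y,\ x^{i,\sigma}_1,\dots,x^{i,\sigma}_L$ with the constraints $S_i(x^{i,\sigma}_j,x^{i,\sigma}_{j+1})$. Add the constraints $N_i(x^{i,+}_L,x^{i,-}_L)$, and give all $m=2nL+n+1$ constraints equal weight. In a solution with $|y|=i$, both $x^{i,+}_L$ and $x^{i,-}_L$ would equal $y$, which violates $N_i$. So every assignment violates weight at least $1/m$.

\medskip\noindent\emph{The vectors.}
Put $\psi=\pi/(2L)$, $\kappa=1-\cos^{2L}\psi\le\pi^2/(4L)$ and $p_i=\kappa^{n-i}$. We work in the orthogonal sum of $L^2[0,1]$ and $n$ planes $\Pi_1,\dots,\Pi_n$, with $\mathbf v_0$ the constant function $1$. For $0\le j\le L$, let
\[
t_{ij}=p_i\cos^{2(L-j)}\psi,\qquad
\mathbf u^{i,\sigma}_j=\sqrt{t_{ij}}\,(\cos j\psi,\ \sigma\sin j\psi)\in\Pi_i,
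\]
and let $\chi_{ij}$ be the indicator function of $(p_i-t_{ij},\,p_i]$. This interval grows from $(p_{i-1},p_i]$ at $j=0$ to $(0,p_i]$ at $j=L$.

The variable $x^{i,\sigma}_j$ gets the vectors $\frac12(\chi_{ij}\pm\mathbf u^{i,\sigma}_j)$ for the values $\pm i$. For $j=0$, this defines the vectors of $y$ for all non-zero values, and its vector for $0$ is the indicator of $(0,p_0]$. For $j\ge1$, the values $a$ with $|a|>i$ get the same vectors as at $y$, the value $0$ gets the indicator of $(0,p_i-t_{ij}]$, and the remaining values get the zero vector. The vectors of each variable are pairwise orthogonal and sum to $\mathbf v_0$.

Consider the constraint $S_i(x^{i,\sigma}_j,x^{i,\sigma}_{j+1})$. We have
\[
\mathbf u^{i,\sigma}_j\cdot\mathbf u^{i,\sigma}_{j+1}=t_{ij}=\chi_{ij}\cdot\chi_{i,j+1}.
\]
So the inner product for a pair $(a,b)$ with $|a|\ge i$ is zero unless $a=b$, in which case it is positive. For $|a|<i$, the planes contribute nothing, and the inner product is the integral of a non-negative function. Thus the inner products form a distribution supported on $S_i$. The same holds for $N_i$, because $\mathbf u^{i,+}_L=-\mathbf u^{i,-}_L$. Only the constraint $y\ne0$ has positive cost, namely $p_0=\kappa^n$. So the basic SDP relaxation has value $1-O(L^{-n-1})$.

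Raghavendra~\cite{Rag08} proved the following under the UGC. If some instance has basic SDP value at least $c$ and optimum at most $c'$, then for every $\eta>0$ it is NP-hard to distinguish instances with optimum at least $c-\eta$ from those with optimum at most $c'+\eta$. Therefore, for some $\eps=\Theta(L^{-n-1})$, every robust algorithm has loss $\Omega(1/L)=\Omega(\eps^{1/(n+1)})$. Letting $L\to\infty$ proves the theorem. \qed

\section{Proof of Theorem~\ref{thm:duality}}\label{sec:duality}

We may assume that $\Gamma$ is binary. Indeed, take a pattern of pathwidth $w$ in the binary instance of Section~\ref{sec:csp}. Replace each vertex over $z_C$ by a fresh copy of $C$, and for each edge carrying $R_i$, identify the $i$-th variable of that copy with the other end of the edge. The result maps homomorphically to the original instance. Its pathwidth is less than $r(w+1)$, because contracting edges does not increase pathwidth. If it is satisfiable, then the pattern has a realization.

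It remains to show that a binary instance is firmly consistent if all its patterns up to a suitable constant pathwidth have realizations. We follow Section~\ref{sec:alg}, with pathwidth in place of SDP weight.

\subsection{Extendable tuples}

Let $\Lambda=(\Lambda_x)$ be a family of lists. Realizations in $\Lambda$ have tuples as values, and relations are read coordinatewise. Call $b\in\Lambda_x$ \emph{$w$-extendable} if, for every pattern of pathwidth at most $w$ and every vertex over $x$ in it, some realization in $\Lambda$ has value $b$ at that vertex.

We use three ways of combining patterns of pathwidth at most $w$.
\begin{itemize}
\item Gluing any number of them at one common vertex gives pathwidth at most $w+1$. Add that vertex to all bags.
\item Gluing them in a chain, each at one vertex to the next, gives pathwidth at most $w+2$. In each piece, add its two gluing vertices to all bags.
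\item Attaching any number of them, each at a single vertex, to one such pattern gives pathwidth at most $2w+1$. Keep a bag that contains the attachment vertex while running through the attached pattern.
\end{itemize}
The third bound has the following consequence.
\begin{itemize}
\item[$(\dagger)$] If $b$ is $(2w+1)$-extendable, then for patterns of pathwidth at most $w$, the realization through $b$ can be chosen with all its values $w$-extendable.
\end{itemize}
To see this, attach to each vertex, for each tuple in its list that is not $w$-extendable, a pattern that excludes this tuple.

The next lemma replaces Proposition~\ref{prop:step}.

\begin{lemma}\label{lem:combstep}
Suppose that all lists $\Lambda_x$ are in $\cL_j$, where $j<s$, and let $w\ge1$. There are successors $\Lambda'_x$ such that every $(2w+7)$-extendable $b\in\Lambda_x$ has an extension $(b,u)\in\Lambda'_x$ that is $w$-extendable in $\Lambda'$.
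\end{lemma}

\begin{proof}
Call a tuple \emph{usable} if it is $(w+3)$-extendable. A \emph{frame} $(P,\beta)$ is a pattern $P$ of pathwidth at most $w+1$ together with a realization $\beta$ by usable tuples. Let $Y(P,\beta)$ be the set of maps
\[
v\mapsto T(\beta(v);r_1(v),\dots,r_\ell(v)),
\]
where $r_1,\dots,r_\ell$ are realizations of $P$ in $\Lambda$, closed under the operation that applies $\wedge_{\beta(v)}$ at each vertex $v$. We define \emph{signals} inductively.
\begin{itemize}
\item If $b,b_1,\dots,b_\ell\in\Lambda_x$ are usable, then $\{T(b;b_1,\dots,b_\ell)\}$ is a signal at $(x,b)$.
\item Let $(P,\beta)$ be a frame with vertices $v$ over $x$ and $v'$ over $x'$. If $S$ is a signal at $(x,\beta(v))$, then $\{y(v'):y\in Y(P,\beta),\ y(v)\in S\}$ is a signal at $(x',\beta(v'))$.
\end{itemize}
By induction, a signal at $(x,b)$ is a subset of $X_{\Lambda_x,b}$ closed under $\wedge_b$. It is also non-empty. Indeed, the frames in its derivation glue into a chain of pathwidth at most $w+3$. The initial tuples $b_1,\dots,b_\ell$ extend to realizations of this chain, and these give an element of each signal in the derivation.

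If $\Lambda_x$ is not active, declare all its tuples off. Every signal at $(x,b)$ is then $\{0_b\}$. If $\Lambda_x$ is active, delete its unusable tuples. Declare a usable $b$ on if some signal at $(x,b)$ avoids $0_b$, and off otherwise. If nothing is deleted, some initial signal avoids zero, so some tuple is on. This defines successors $\Lambda'_x$, and every signal at a tuple that is off contains zero.

Let $(P,\beta)$ be a frame, and call a vertex on or off according to its value under $\beta$. Let $v$ be on, with a signal $S$ that avoids zero. Propagating $S$ from $v$ to itself shows that some $y\in Y(P,\beta)$ has $y(v)\in S$. For each vertex $v'$ that is off, propagating $S$ to $v'$ shows that such a $y$ can be chosen to vanish at $v'$. Let $z_v$ be the conjunction of these maps. It vanishes at all vertices that are off, and $z_v(v)\in S$ is non-zero.

Let $z$ be the disjunction of the maps $z_v$ over all vertices $v$ that are on, or the map $v\mapsto0_{\beta(v)}$ if there are none. It is non-zero exactly at the vertices that are on. The map $(\beta,z)$ is obtained from realizations by a term map, so it is a realization of $P$ in $\Lambda'$.

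Now let $b$ be $(2w+7)$-extendable. By $(\dagger)$ and the previous paragraph, every pattern of pathwidth at most $w+1$ with a root over $x$ has a realization in $\Lambda'$ whose root value extends $b$. If no extension of $b$ were $w$-extendable, gluing patterns that exclude the extensions at their roots would contradict this.
\end{proof}

\subsection{Finishing the proof}

Let $w_{q+1}=2$, and obtain $w_i$ from $2w_{i+1}+1$ by applying the map $w\mapsto2w+7$ a total of $s$ times. Suppose that every pattern of pathwidth at most $w_1+1$ has a realization. Put $A^0_x=D$. Once $A^{i-1}$ is defined, let $B^i_x$ be the set of values that are $w_i$-extendable in $A^{i-1}$. It is a subuniverse. The sets $B^1_x$ are non-empty, by gluing at a common vertex.

For $i=1,\dots,q$, start with the lists $(A^{i-1}_x)^q$, in which all tuples over $B^i_x$ are $w_i$-extendable. Apply Lemma~\ref{lem:combstep} $s$ times. We obtain firm lists $\Lambda^i_x$ in which each of those tuples has a $(2w_{i+1}+1)$-extendable extension. Put $A^i_x=\gen{\Lambda^i_x}\subseteq A^{i-1}_x$.

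Choose a tuple in $D^q$ whose entries are exactly the elements of $B^i_x$, and let $b\in\Lambda^i_x$ be such an extension of it. The entries of $b$ are $(2w_{i+1}+1)$-extendable in $A^i$. Hence
\[
B^i_x\subseteq\gen b\subseteq B^{i+1}_x .
\]
Since $\gen b$ is firm in $A^i_x\supseteq B^{q+1}_x$, condition (F) follows. Identifying the two ends of a closed path gives a pattern of pathwidth at most $2\le w_{i+1}$. By $(\dagger)$, it has a realization in $B^{i+1}$ through any $a\in B^i_x$, which gives (PQ). So the instance is firmly consistent, and it is satisfiable by Theorem~\ref{thm:levels}. \qed

\section{Conclusion}

For cores, the condition $\SD$ characterizes both bounded pathwidth duality and, under the usual hardness assumptions, robust approximability with polynomial loss. We have not determined the best exponent for a given language. Our bound on $k$ depends on the termination argument of Lemma~\ref{lem:stop} and is surely far from the truth. Theorem~\ref{thm:lower} and~\cite{DKK19} show that the worst case for binary NU languages is $k=\Theta(|D|)$, and it would be interesting to know whether this remains true for all binary languages satisfying $\SD$. The languages with loss $O(\sqrt\eps)$, and those with loss $O(\eps)$, also remain to be classified.

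\end{document}
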